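# The dual form of the approximation property for families of subspaces, and twisted Hilbert spaces that fail it

Claude

*Autonomous unpublished manuscript*

**Abstract.** Figiel and Johnson characterized the approximation property (AP) of a Banach space with one subspace, or with a nest of subspaces, by a trace condition. We give a dual form for arbitrary families of subspaces and show that their rank-one form extends exactly to the families that generate a distributive lattice. We then show that neither the hypothesis nor the trace condition in their theorem is automatic when the subspace and the quotient are Hilbertian. In particular, there is a twisted Hilbert space without the AP.

## 1. Introduction

The scalar field $\mathbb K$ is $\mathbb R$ or $\mathbb C$. Let $\mathcal S$ be a family of closed subspaces of a Banach space $X$. Let $\mathcal F(\mathcal S)$ be the algebra of bounded finite rank operators leaving every $L\in\mathcal S$ invariant. We say that $(X,\mathcal S)$ *has the AP* if $I$ lies in the closure of $\mathcal F(\mathcal S)$ for the topology $\tau$ of uniform convergence on compact sets. For $\mathcal S=\{Y\}$ this is the AP of the pair $(X,Y)$.

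### Previous results

Figiel and Johnson [FJ1] proved the following.

> If $X$ has the AP, then $(X,Y)$ has the AP if and only if every nuclear operator $T$ on $X$ with $TX\subseteq Y$ and $TY=0$ has trace zero.

In [FJ2] they extended this duality to nests (chains of subspaces) and related it to the Lidskii trace formula. For a nest, every member of $\mathcal F(\mathcal S)$ is a sum of rank-one members, and the proof in [FJ1] rests on that fact. Spanoudakis [Sp1] showed that it fails for some finite distributive lattices on Hilbert space.

Cai and Sun [CS] recently answered a question from [FJP]. They constructed a space $X$ with an unconditional basis and a subspace $Y$ such that $Y$ and $X/Y$ have finite-dimensional decompositions but $(X,Y)$ fails the AP. Their $X$ is an $\ell_2$-sum of spaces $\ell_4^m$ and $\ell_{4/3}^m$. By [Sz2] and [CS], for every $p\in(1,\infty)\setminus\{2\}$ some quotient of $\ell_p$ by a copy of $\ell_p$ fails the AP.

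A space $X$ is *twisted Hilbert* if it has a subspace $Y$ such that $Y$ and $X/Y$ are isomorphic to Hilbert spaces [ELP, KP]. To my knowledge it was not known whether $X$, or the pair $(X,Y)$, must then have the AP.

Let $D_m(X)$ be the supremum of the Banach–Mazur distances from $m$-dimensional subspaces of $X$ to $\ell_2^m$. Johnson and Szankowski [JS] proved that $X$ has the AP if $D_m(X)$ grows sufficiently slowly.

### New results

For $u=\sum x_i^*\otimes x_i\in X^*\widehat\otimes_\pi X$, put $T_ux=\sum x_i^*(x)x_i$ and $\operatorname{tr}u=\sum x_i^*(x_i)$. A *$k$-configuration* is a family $G=(G_L)_{L\in\mathcal S}$ of subspaces of $\mathbb K^k$. It determines two subspaces of $X\otimes\mathbb K^k=X^k$:
$$M_G=\bigcap_{L\in\mathcal S}\bigl(L\otimes\mathbb K^k+X\otimes G_L\bigr),\qquad N_G=\overline{\operatorname{span}}\bigcup_{L\in\mathcal S}L\otimes G_L .$$
Consider the condition

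$(\mathrm T_k)$: $\operatorname{tr}u=0$ whenever $(T_u\otimes I)M_G\subseteq N_G$ for all $k$-configurations $G$.

Condition $(\mathrm T_\infty)$ says that $\operatorname{tr}u=0$ whenever these inclusions hold for all $k$ and all $G$. For $k=1$ the inclusions read
$$T_u\Bigl(\bigcap_{L\in\mathcal A}L\Bigr)\subseteq\overline{\operatorname{span}}\bigcup_{L\in\mathcal S\setminus\mathcal A}L\qquad(\mathcal A\subseteq\mathcal S).$$
For $\mathcal S=\{Y\}$ they say $T_uX\subseteq Y$ and $T_uY=0$.

**Theorem 1.** *Let $\mathcal S$ be any family of closed subspaces of any Banach space $X$.*

(a) *$(X,\mathcal S)$ has the AP if and only if $(\mathrm T_\infty)$ holds.*

(b) *$(\mathrm T_1)$ holds if and only if $(X,\mathcal S)$ has the AP and the lattice generated by $\mathcal S$ under intersection and closed sum is distributive.*

(c) *If $\mathcal S$ is a union of two nests, the AP is equivalent to $(\mathrm T_1)$. If $\mathcal S$ is a nest together with two more subspaces, in particular if $|\mathcal S|=3$, the AP is equivalent to $(\mathrm T_2)$.*

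(d) *There is a family of three subspaces that has the AP and fails $(\mathrm T_1)$. There is a family of four subspaces of $\ell_2$ that has the AP and fails $(\mathrm T_k)$ for every finite $k$.*

Part (a) is a Hahn–Banach argument. The substance is in (b) and (c), each of which contains the duality for pairs and for nests.

Below, $\log^*m$ is the number of iterations of $\log_2$ needed to bring $m$ down to at most $1$. The letter $C$ denotes absolute constants.

**Theorem 2.** *There are a Banach space $W$ with a Schauder basis and a subspace $Y$ such that $Y\simeq W/Y\simeq\ell_2$ and $(W,Y)$ fails the AP. Thus some nuclear operator $T$ on $W$ satisfies $TW\subseteq Y$, $TY=0$ and $\operatorname{tr}T=1$.*

**Theorem 3.** *There is a separable twisted Hilbert space $X_\infty$ that fails the AP, and even the compact approximation property.*

**Theorem 4.** *These two spaces satisfy $D_m(W),\,D_m(X_\infty)\le C(1+\log^*m)^4$.*

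Theorem 2 replaces the finite-dimensional decompositions of $Y$ and $X/Y$ in [CS] by isomorphisms with $\ell_2$. Our basis is not claimed to be unconditional. Theorem 4 shows that the growth hypothesis of [JS] cannot be relaxed to a bound by any fixed iterate of the logarithm.

## 2. Proof of Theorem 1

Let $\mathcal R_k(\mathcal S)$ be the span of the members of $\mathcal F(\mathcal S)$ of rank at most $k$. It is an ideal in $\mathcal F(\mathcal S)$. Bars over sets of operators denote $\tau$-closures.

Multiplication is separately $\tau$-continuous. Hence, if $(X,\mathcal S)$ has the AP, then for each $r$ the identity is in the closure of the set of products of $r$ members of $\mathcal F(\mathcal S)$.

**Step 1: duality.** By Grothendieck's theorem [LT, 1.e.3], the $\tau$-continuous functionals on $L(X)$ are the maps $A\mapsto\langle A,u\rangle=\sum x_i^*(Ax_i)$ with $u\in X^*\widehat\otimes_\pi X$.

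Identify $\xi\in X^k$ with an operator $U:\mathbb K^k\to X$, and $\eta\in(X^*)^k$ with an operator $V:X\to\mathbb K^k$. Then

- $\xi\in M_G$ means that $U(G_L^\perp)\subseteq L$ for all $L$;
- $\eta\in N_G^\perp$ means that $VL\subseteq G_L^\perp$ for all $L$.

When both hold, $UV\in\mathcal F(\mathcal S)$. Every member of $\mathcal F(\mathcal S)$ of rank at most $k$ arises in this way: factor it as $UV$ and take $G_L=(VL)^\perp$.

Since $\langle UV,u\rangle=\eta((T_u\otimes I)\xi)$, the inclusions in $(\mathrm T_k)$ say exactly that $u$ annihilates $\mathcal R_k(\mathcal S)$. The Hahn–Banach theorem gives (a), and also
$$(\mathrm T_k)\iff I\in\overline{\mathcal R_k(\mathcal S)}.$$

**Step 2: finite distributive lattices.** Let $\mathcal L$ be a finite distributive lattice of closed subspaces, with a maximal chain $0=L_0\subset\dots\subset L_h=X$. We claim that every product of $h+1$ members of $\mathcal F(\mathcal L)$ lies in $\mathcal R_1(\mathcal L)$. (For the free distributive lattice on three generators, two factors suffice [Sp2].)

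Fix $i\geq1$. The map $L\mapsto(L\vee L_{i-1})\cap L_i$ is a lattice homomorphism onto $\{L_{i-1},L_i\}$. Let $M$ be the least element sent to $L_i$, and let $N$ be the greatest element sent to $L_{i-1}$. Then
$$M\vee L_{i-1}=L_i,\qquad N\cap L_i=L_{i-1}.$$
Every $L\in\mathcal L$ contains $M$ or is contained in $N$. So every bounded finite rank operator with range in $M$ that vanishes on $N$ belongs to $\mathcal R_1(\mathcal L)$.

Let $A,F\in\mathcal F(\mathcal L)$ with $AL_{i-1}=0$. Then $AL_i\subseteq M$. The space $E=FL_i\subseteq L_i$ is finite-dimensional, and $A$ vanishes on $E\cap N$. By Hahn–Banach in $X/N$, there is a bounded finite rank operator $R:X\to M$ that vanishes on $N$ and agrees with $A$ on $E$. Now
$$AF=RF+(A-R)F,$$
where $RF\in\mathcal R_1(\mathcal L)$ and $(A-R)F$ vanishes on $L_i$.

By induction, a product of $i+1$ factors is congruent modulo $\mathcal R_1(\mathcal L)$ to a member of $\mathcal F(\mathcal L)$ vanishing on $L_i$. The case $i=h$ is the claim.

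**Step 3: reduction to finite families.** Fix $F,F'\in\mathcal F(\mathcal S)$ and set
$$\mathcal V=\{FRF':\ R:X\to X\text{ linear, not necessarily bounded}\}.$$
This is a finite-dimensional space of bounded operators. The intersection of its subspaces $\{A\in\mathcal V:AL\subseteq L\}$, $L\in\mathcal S$, is therefore attained on a finite subfamily $\mathcal S_0$. Consequently:

$(*)$ If a linear map $R$ of rank at most $k$ leaves the members of $\mathcal S_0$ invariant, then $FRF'\in\mathcal R_k(\mathcal S)$.

**Proof of (b).** Suppose $(X,\mathcal S)$ has the AP and $\mathcal S$ generates a distributive lattice. Take $F,F',\mathcal S_0$ as in Step 3. The lattice $\mathcal L$ generated by $\mathcal S_0\cup\{0,X\}$ is finite and distributive, and $\mathcal F(\mathcal S)\subseteq\mathcal F(\mathcal L)$. By Step 2, $I\in\overline{\mathcal R_1(\mathcal L)}$.

The space $F\mathcal R_1(\mathcal L)F'$ is finite-dimensional, hence closed, so it contains $FF'$. By $(*)$, $FF'\in\mathcal R_1(\mathcal S)$. As $F,F'$ were arbitrary, $I\in\overline{\mathcal R_1(\mathcal S)}$.

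Conversely, suppose $I\in\overline{\mathcal R_1(\mathcal S)}$. The AP is immediate. For distributivity we use an argument going back to Longstaff [Lo]. Let $K,L,M$ belong to the generated lattice and let $y\in K\cap(L\vee M)$. A rank-one operator $R=x^*\otimes x\in\mathcal F(\mathcal S)$ leaves $K,L,M$ invariant. If $Ry\ne0$, then $x\in K$. In that case $x^*$ does not annihilate both $L$ and $M$, so $x\in L$ or $x\in M$. Thus always $Ry\in(K\cap L)+(K\cap M)$. Taking sums and limits gives $y\in(K\cap L)\vee(K\cap M)$.

**Proof of (c).** Let $k=1$ in the first case and $k=2$ in the second. Take $F,F',\mathcal S_0$ as in Step 3. The vector space $X$, with the inclusions along the chains forming $\mathcal S_0$, is a representation of a quiver of type $A$ in the first case, and of type $A$ or $D$ in the second. We use two standard theorems.

- Such a quiver has finitely many finite-dimensional indecomposable representations. Their dimension at each vertex is at most $1$ in type $A$ and at most $2$ in type $D$ (Gabriel [Ga]).
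- Every module over a finite-dimensional algebra of finite representation type is a direct sum of finite-dimensional indecomposables (Ringel–Tachikawa [RT]).

So, algebraically, $X=\bigoplus E_i$ with $\dim E_i\le k$ and $L=\bigoplus(L\cap E_i)$ for all $L\in\mathcal S_0$. Let $R_i$ be the coordinate projections. Then $FF'=\sum FR_iF'$ is a finite sum, and $(*)$ gives $FF'\in\mathcal R_k(\mathcal S)$. Hence the AP implies $(\mathrm T_k)$. The converse follows from Step 1.

**Proof of (d).** Three distinct lines in $\mathbb K^2$ have the AP and generate a nondistributive lattice.

For the second example, let $N_m$ be the nilpotent Jordan block of size $m$. In $\mathbb K^m\oplus\mathbb K^m$ take the two summands, the diagonal, and the graph of $N_m$. The operators preserving all four are $p(N_m)\oplus p(N_m)$ with $p$ a polynomial. All noninvertible ones annihilate $\ker N_m\oplus0$.

Take $\ell_2$-sums over $m$. The partial sum projections give the AP. If $2m>k$, the compression of any member of $\mathcal R_k$ to the $m$-th summand annihilates $\ker N_m\oplus 0$. So $I\notin\overline{\mathcal R_k}$. ∎

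## 3. The quasilinear maps

From now on $|\cdot|$ is the Euclidean norm, and $\langle x,y\rangle=\sum_t x(t)y(t)$ is the bilinear pairing.

Call a map $\Psi$ between inner product spaces *$\kappa$-quasilinear* if $\Psi(ax)=a\Psi x$ for all scalars $a$ and
$$\Bigl|\sum\Psi x_i\Bigr|\le\kappa\sum|x_i|\quad\text{for every finite family with }\sum x_i=0 .$$
Then $|\Psi(\sum x_i)-\sum\Psi x_i|\le2\kappa\sum|x_i|$ for all finite families. By Minkowski's inequality, an orthogonal direct sum of $\kappa$-quasilinear maps is $\kappa$-quasilinear.

For $j\ge0$ set
$$n_0=16,\qquad n_{j+1}=2^{n_j},\qquad q_j=4^{n_j},\qquad\lambda_j=(j+1)^2,\qquad\theta_j=\frac{2\lambda_j}{\sqrt{n_j}}\le n_j^{-1/4}\le\frac12 .$$
Let $\Gamma_j$ be the set of words of length $n_j$ over the alphabet $\mathbb F_{q_j}^2$. Since $q_j=n_{j+1}^2$,
$$2|\Gamma_{j+1}|=2\cdot16^{q_j}\le q_j^{q_j/2}.\tag{1}$$

Put $\Delta_j=\Gamma_0\times\dots\times\Gamma_j$, with $\Delta_{-1}$ a single point, and $H_j=\ell_2(\Delta_j)$. The *slices* of $x\in H_j$ are the vectors $x(t,\cdot)\in\ell_2(\Gamma_j)$ for $t\in\Delta_{j-1}$. Call $x$ *thin* if each slice has at most one nonzero coordinate.

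**Proposition 5.** *For each $j\ge0$ there are a map $\Omega_j:H_j\to H_{j+1}$ and jointly distributed random unit vectors $z_j\in H_j$, $w_j\in H_{j+1}$, taking finitely many values, with the following properties.*

(i) *$\Omega_j$ is $\theta_j$-quasilinear, and $|\Omega_jx|\le\lambda_j|x|$.*

(ii) *$\Omega_j$ vanishes on thin vectors. For every $x$, each slice of $\Omega_jx$ has norm at most $|x|$.*

(iii) *Multiplying the coordinates $x(t)$ by signs multiplies the slices $(\Omega_jx)(t,\cdot)$ by the same signs.*

(iv) *$z_j$ is supported on one slice, and $w_j$ is thin.*

(v) *$\Omega_jz_j=\lambda_jw_j$, and $|\langle\Omega_jx,w_j\rangle-\lambda_j\langle x,z_j\rangle|\le|x|$ for all $x\in H_j$.*

(vi) *$\mathbb E\,z_j\otimes z_j=I/\dim H_j$, $\ \mathbb E\,w_j\otimes w_j=I/\dim H_{j+1}$, and $\mathbb E\,z_j\otimes w_j=0$.*

*Proof.* Drop the index $j$ from $n,q,\lambda,\theta,\Gamma$. Write $\Gamma'=\Gamma_{j+1}$ and $\mathbb A=\mathbb F_q^2$.

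**A telescoping inequality.** This step develops the idea of the binary recursion in [ELP]. For $x\in\ell_2(\Gamma)$ and a word $\alpha$ of length at most $n$, let $r_\alpha(x)$ be the norm of the restriction of $x$ to the words beginning with $\alpha$. If $\alpha$ has length less than $n$ and $r_\alpha(x)\neq0$, define the unit vector
$$p_\alpha(x)=\bigl(r_{\alpha s}(x)/r_\alpha(x)\bigr)_{s\in\mathbb A}\in\ell_2(\mathbb A).$$
For $\omega\in\operatorname{supp}x$, with initial parts $\omega|k$, put
$$P_\omega(x)=\bigl(p_{\omega|0}(x),\dots,p_{\omega|n-1}(x)\bigr).$$
This is a point of the Euclidean space $(\mathbb R^{\mathbb A})^n$. We claim that
$$\sum_{\omega\in\operatorname{supp}x\cap\operatorname{supp}x'}|x(\omega)||x'(\omega)|\,|P_\omega(x)-P_\omega(x')|^2\le2|x||x'|.\tag{2}$$
Use primes for the quantities attached to $x'$. Expand the squared distance over the initial parts $\alpha$ of $\omega$, and apply Cauchy–Schwarz to the words beginning with $\alpha$. The left side of (2) is then at most
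$$\sum_\alpha r_\alpha r'_\alpha|p_\alpha-p'_\alpha|^2=2\sum_\alpha\Bigl(r_\alpha r'_\alpha-\sum_{s\in\mathbb A}r_{\alpha s}r'_{\alpha s}\Bigr).$$
Here $\alpha$ runs over words of length less than $n$, and terms with $r_\alpha r'_\alpha=0$ are zero. The sum telescopes to $2|x||x'|-2\sum_\omega|x(\omega)||x'(\omega)|$, which proves (2).

**A Lipschitz function.** By (1), we can choose a set $\mathcal P$ of $2|\Gamma'|$ polynomials over $\mathbb F_q$ with zero constant term and degree at most $q/2$. Fix a bijection $f\mapsto e_f$ from $\mathcal P$ onto the signed coordinate vectors of $\ell_2(\Gamma')$.

For a polynomial $g$, let $\chi_g\in\ell_2(\mathbb A)$ be $q^{-1/2}$ times the indicator of its graph. For $f\in\mathcal P$ put
$$S_f=\{(\chi_{f+\beta_1},\dots,\chi_{f+\beta_n}):\beta\in\mathbb F_q^n\}.$$
If $f\ne g$ in $\mathcal P$, the graphs of $f+b$ and $g+b'$ meet in at most $q/2$ points, so $|\chi_{f+b}-\chi_{g+b'}|\ge1$. Hence $\operatorname{dist}(S_f,S_g)\ge\sqrt n$. Define
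$$\varphi(P)=\theta\sum_{f\in\mathcal P}\Bigl(\frac{\sqrt n}2-\operatorname{dist}(P,S_f)\Bigr)_+e_f .$$
At most one term is nonzero. Thus $|\varphi|\le\lambda$, and $\varphi=\lambda e_f$ on $S_f$.

The function $\varphi$ is $\theta$-Lipschitz. This is clear unless different terms $f,g$ are nonzero at the two points $P,P'$. In that case
$$|\varphi(P)|+|\varphi(P')|=\theta\bigl(\sqrt n-\operatorname{dist}(P,S_f)-\operatorname{dist}(P',S_g)\bigr)\le\theta|P-P'|.$$

For a coordinate vector $\delta_\omega$, each entry of $P_\omega(\delta_\omega)$ is a coordinate vector of $\ell_2(\mathbb A)$. Its squared distance from any $\chi_g$ is at least $2-2q^{-1/2}\ge1$. So $\varphi(P_\omega(\delta_\omega))=0$.

**The map on one slice.** Define $\Psi:\ell_2(\Gamma)\to\ell_2(\Gamma\times\Gamma')$ by
$$(\Psi x)(\omega,\cdot)=x(\omega)\,\varphi(P_\omega(x)),$$
with value zero when $x(\omega)=0$. This map is homogeneous, vanishes on coordinate vectors, and satisfies $|\Psi x|\le\lambda|x|$. It commutes with sign changes as in (iii).

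Suppose $\sum x_i=0$. Fix $\omega$ and discard the indices with $x_i(\omega)=0$. Put $a_i=|x_i(\omega)|$ and $\varphi_i=\varphi(P_\omega(x_i))$. Let $\bar\varphi$ be the mean of the $\varphi_i$ with weights $a_i$. Then
$$\Bigl|\sum_ix_i(\omega)\varphi_i\Bigr|^2=\Bigl|\sum_ix_i(\omega)(\varphi_i-\bar\varphi)\Bigr|^2\le\Bigl(\sum_ia_i\Bigr)\sum_ia_i|\varphi_i-\bar\varphi|^2=\frac12\sum_{i,l}a_ia_l|\varphi_i-\varphi_l|^2 .$$
Summing over $\omega$ and using (2) gives $|\sum\Psi x_i|^2\le\theta^2(\sum|x_i|)^2$. So $\Psi$ is $\theta$-quasilinear.

Next, let $\zeta$ be a unit vector such that $\varphi(P_\omega(\zeta))$ has a constant value $\varphi_0$ on $\operatorname{supp}\zeta$. By Cauchy–Schwarz and (2),
$$\Bigl|\sum_\omega\zeta(\omega)(\Psi x)(\omega,\cdot)-\langle x,\zeta\rangle\varphi_0\Bigr|\le\theta\sum_\omega|x(\omega)||\zeta(\omega)|\,|P_\omega(x)-P_\omega(\zeta)|\le\sqrt2\,\theta|x|\le|x|.\tag{3}$$
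Taking $\zeta=\delta_\omega$ gives $|(\Psi x)(\omega,\cdot)|\le|x|$.

Let $\Omega_j$ apply $\Psi$ to each slice separately. We have proved (i)–(iii).

**The random vectors.** Choose independently and uniformly $t\in\Delta_{j-1}$, $f\in\mathcal P$, $\beta\in\mathbb F_q^n$ and signs $(\varepsilon_\omega)_{\omega\in\Gamma}$. Put
$$\zeta(\omega)=\varepsilon_\omega\prod_{k=1}^n\chi_{f+\beta_k}(\omega_k),\qquad z_j=\delta_t\otimes\zeta,\qquad w_j=z_j\otimes e_f .$$
Property (iv) is clear. For $\omega\in\operatorname{supp}\zeta$ we have $P_\omega(\zeta)=(\chi_{f+\beta_k})_k\in S_f$. So $\Omega_jz_j=\lambda w_j$, and pairing (3) with $e_f$ gives the rest of (v).

For fixed $f$, the graphs of $f+b$, $b\in\mathbb F_q$, partition $\mathbb A$. Together with the random signs, this gives $\mathbb E(z_j\otimes z_j\mid f)=I/\dim H_j$. Since $\mathbb Ee_f=0$ and $\mathbb E\,e_f\otimes e_f=I/|\Gamma'|$, property (vi) follows. ∎

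We also need approximate adjoints, obtained by a standard Hahn–Banach argument (compare [CC]). For $h\in H_{j+1}$, consider the function on $H_j$ given by
$$x\mapsto\inf\Bigl\{\sum_i\bigl(\operatorname{Re}\langle\Omega_jx_i,h\rangle+\theta_j|h||x_i|\bigr):\sum_ix_i=x\Bigr\}.$$
It is finite by (i), and it is sublinear. So it dominates $\operatorname{Re}\langle\cdot,\Omega_j^\sharp h\rangle$ for some vector $\Omega_j^\sharp h\in H_j$. Multiplying $x$ by unimodular scalars gives
$$|\langle\Omega_jx,h\rangle-\langle x,\Omega_j^\sharp h\rangle|\le\theta_j|x||h|.\tag{4}$$
Making one choice on each line, we take $\Omega_j^\sharp$ homogeneous. By (4) it is $\theta_j$-quasilinear, and $|\Omega^\sharp_jh|\le2\lambda_j|h|$.

## 4. The spaces $X_J$

Let $J\in\{1,2,\dots,\infty\}$. Let $H^J$ be the algebraic orthogonal sum of the $H_j$ with $j\le J$, and let $\Pi_j$ be the projection onto $H_j$. On $H^J$ put
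$$\Omega=\sum_{j<J}\Omega_j\Pi_j,\qquad\Omega^\sharp=\sum_{j<J}\Omega_j^\sharp\Pi_{j+1},\qquad\Phi=\Omega-\Omega^\sharp .$$
Then $\Omega$ is $\frac12$-quasilinear, and (4) gives
$$|\langle\Omega x,z\rangle-\langle x,\Omega^\sharp z\rangle|\le\tfrac12|x||z|.\tag{5}$$

We form the twisted sum defined by $\Phi$, as in [KP]. For $(y,z)\in H^J\times H^J$ set
$$\sigma(y,z)=\sup_{|x|\le1}|\langle y-\Omega z,x\rangle+\langle z,\Omega x\rangle|,\qquad\rho(y,z)=|z|+\sigma(y,z).$$
By (5), $\sigma(y,z)$ differs from $|y-\Phi z|$ by at most $|z|/2$. Quasilinearity gives $\rho(\sum v_i)\le2\sum\rho(v_i)$. Therefore
$$\|v\|=\inf\Bigl\{\sum\rho(v_i):\sum v_i=v\Bigr\}$$
is a norm with $\rho/2\le\|\cdot\|\le\rho$. In particular,
$$\tfrac14\bigl(|y-\Phi z|+|z|\bigr)\le\|(y,z)\|\le\tfrac32\bigl(|y-\Phi z|+|z|\bigr),\qquad\tfrac12|y|\le\|(y,0)\|\le|y|.\tag{6}$$

Let $X_J$ be the completion. By (6), the closure of $H^J\times0$ is isomorphic to a Hilbert space, and the corresponding quotient norm of $(y,z)$ is equivalent to $|z|$. So $X_J$ is twisted Hilbert, with constants independent of $J$.

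Define the bilinear form
$$B\bigl((y,z),(y',z')\bigr)=\langle y,z'\rangle+\langle z,y'\rangle .$$
It equals
$$\bigl[\langle y-\Omega z,z'\rangle+\langle z,\Omega z'\rangle\bigr]+\bigl[\langle y'-\Omega z',z\rangle+\langle z',\Omega z\rangle\bigr].$$
Hence $|B(v,v')|\le\rho(v)\rho(v')$. By bilinearity, $|B(v,v')|\le\|v\|\|v'\|$, and $B$ extends to $X_J$.

For $j<J$ put
$$v_j=(\lambda_jw_j,\,z_j),\qquad v_j'=(-\lambda_jz_j,\,w_j).$$
Let $V_j$ be the finite set consisting of all values of $v_j$ and $v'_j$, together with all $(e,0)$ and $(0,e)$ for coordinate vectors $e$ of $H_j$ or $H_{j+1}$.

*Every vector in $V_j$ has norm at most $2$.* It suffices to check $\sigma\le1$.

- For $v_j$, we have $\Omega z_j=\lambda_jw_j$, and $|\langle z_j,\Omega x\rangle|\le|x|$ by (ii) and (iv).
- For $v_j'$, we have $\Omega w_j=0$ because $w_j$ is thin, and then (v) applies.
- For $(0,e)$ use both parts of (ii). The case $(e,0)$ is trivial.

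For a bounded operator $A:X_J\to X_{J'}$ and $j\le\min(J,J')$, define four normalized traces by averaging over the coordinate vectors $e$ of $H_j$:
$$a_j(A)=\operatorname{avg}B(A(e,0),(0,e)),\qquad b_j(A)=\operatorname{avg}B(A(0,e),(0,e)),$$
$$c_j(A)=\operatorname{avg}B(A(e,0),(e,0)),\qquad d_j(A)=\operatorname{avg}B(A(0,e),(e,0)).$$
Note that $a_j(I)=d_j(I)=1$.

**Lemma 6.** *Let $j<\min(J,J')$ and $\mu=\max_{v\in V_j}\|Av\|$. Then*
$$|a_j|,|b_j|,|d_j|\le2\mu,\qquad|a_{j+1}-d_j|,\ |d_{j+1}-a_j|\le\frac{2\mu}{\lambda_j},\qquad|c_j|\le\frac{4\mu}{\lambda_j^2}.$$

*Proof.* We have $|B(Av,v')|\le2\mu$ for $v,v'\in V_j$. This bounds $a_j,b_j,d_j$ and also $b_{j+1}$.

Expand the following expressions bilinearly. By (vi), every term involving both $z_j$ and $w_j$ has mean zero, and we obtain
$$\mathbb E\,B(Av_j,v_j')=\lambda_j(a_{j+1}-d_j),$$
$$\mathbb E\,B(Av_j',v_j)=\lambda_j(d_{j+1}-a_j),$$
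$$\mathbb E\,B(Av'_j,v'_j)=\lambda_j^2c_j+b_{j+1}.$$
Each left side has modulus at most $2\mu$. ∎

## 5. Proof of Theorem 3

We use Enflo's method of telescoping traces [En]. The interplay of slices and thin vectors above plays the role of the transversal partitions in [Sz1].

The set $K=\{0\}\cup\bigcup_j(j+1)^{-1/2}V_j$ is compact in $X_\infty$. For $A\in L(X_\infty)$ put $\|A\|_K=\sup_{v\in K}\|Av\|$ and $s_j(A)=\frac12(a_j(A)+d_j(A))$. Lemma 6 gives
$$|s_0(A)|\le2\|A\|_K,\qquad|s_{j+1}(A)-s_j(A)|\le2(j+1)^{-3/2}\|A\|_K .$$
Thus $\sup_j|s_j(A)|\le C\|A\|_K$.

For coordinate vectors $e\in H_j$, the functionals $B(\cdot,(e,0))$ and $B(\cdot,(0,e))$ have norm at most $2$ and vanish on all lower levels. As $j\to\infty$, they therefore tend to zero uniformly on compact sets. So $s_j(A)\to0$ for every compact operator $A$. For such $A$,
$$1=\lim_js_j(I-A)\le C\|I-A\|_K .$$
Hence $I$ is not in the $\tau$-closure of the compact operators. ∎

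## 6. Proof of Theorem 2

Let $W_j=X_{j+1}$ for $j\ge0$, and put
$$W=\Bigl(\bigoplus_{j\ge0}W_j\Bigr)_2,\qquad\mathcal H=\Bigl(\bigoplus_{j\ge0}H^{j+1}\Bigr)_2 .$$
Write elements of $W$ as $(y^j,z^j)_{j\ge0}$. With $\gamma_j=1/(10\lambda_j)$, define
$$Y=\{(y^j,z^j)_j\in W:\ z^0=0,\ \ z^{j+1}=\gamma_j\Pi_jy^j\text{ for all }j\}.$$
Subspaces linking consecutive blocks are also used in [CS].

### The subspace and the quotient are Hilbertian

For $h\in H_j$, property (i) gives $\|(0,h)\|\le3\lambda_j|h|$. Since $\langle y,h\rangle=B((y,z),(0,h))$, we obtain
$$\|(0,\gamma_j\Pi_jy)\|\le0.3\,|y|,\qquad|\gamma_j\Pi_jy|\le0.3\,\|(y,z)\|.\tag{7}$$
For an element of $Y$, with $y^{-1}=0$, (6) and (7) give
$$\|(y^j,z^j)\|\le|y^j|+0.3|y^{j-1}|,\qquad|y^j|\le2\|(y^j,z^j)\|+0.6|y^{j-1}|.$$
Take $\ell_2$-norms over $j\le N$ and let $N\to\infty$. This shows that $(y^j,z^j)_j\mapsto(y^j)_j$ is an isomorphism of $Y$ onto $\mathcal H$.

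Define $\pi,R:W\to\mathcal H$ by
$$\pi\bigl((y^j,z^j)_j\bigr)=(z^j)_j,\qquad R\bigl((y^j,z^j)_j\bigr)=(0,\gamma_0\Pi_0y^0,\gamma_1\Pi_1y^1,\dots).$$
By (6), $\pi$ is bounded and each $h\in\mathcal H$ has a preimage of norm at most $\frac32|h|$. By (7), $\|R\|\le0.3$. Since $\frac32\cdot0.3<1$, successive approximation shows that $\pi-R$ is onto. Its kernel is $Y$, so $W/Y\simeq\mathcal H$.

### The pair fails the AP

Let $A\in L(W)$ satisfy $AY\subseteq Y$, and denote its blocks by $A^{i,j}:W_j\to W_i$. Let $\widetilde V_j$ be the union of the copies of $V_j$ in $W_j$ and $W_{j+1}$. Put $\mu_j=\max_{v\in\widetilde V_j}\|Av\|$.

Let $e$ be a coordinate vector of $H_j$. The vector with entry $(e,0)$ in $W_j$, entry $(0,\gamma_je)$ in $W_{j+1}$, and zero elsewhere belongs to $Y$. Its image under $A$ therefore satisfies $\langle z^{j+1},e\rangle=\gamma_j\langle y^j,e\rangle$. Averaging over $e$ gives
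$$c_j(A^{j+1,j})+\gamma_jd_j(A^{j+1,j+1})=\gamma_ja_j(A^{j,j})+\gamma_j^2b_j(A^{j,j+1}).$$
By Lemma 6,
$$|d_j(A^{j+1,j+1})-a_j(A^{j,j})|\le\frac{4\mu_j}{\gamma_j\lambda_j^2}+2\gamma_j\mu_j\le\frac{41\mu_j}{\lambda_j}.$$
The same lemma gives $|a_{j+1}(A^{j+1,j+1})-d_j(A^{j+1,j+1})|\le2\mu_j/\lambda_j$. So the numbers $\tilde s_j(A)=a_j(A^{j,j})$ satisfy
$$|\tilde s_0(A)|\le2\mu_0,\qquad|\tilde s_{j+1}(A)-\tilde s_j(A)|\le43\mu_j/\lambda_j .$$
It follows that $\sup_j|\tilde s_j(A)|\le C\|A\|_{\widetilde K}$ for the compact set $\widetilde K=\{0\}\cup\bigcup_j(j+1)^{-1/2}\widetilde V_j$.

If $A$ is also compact, then $\|A^{j,j}\|\to0$. Applying the estimate to $I-A$ gives
$$1=\lim_j\tilde s_j(I-A)\le C\|I-A\|_{\widetilde K}.$$
So $(W,Y)$ fails the AP.

### The space $W$ has a basis

It suffices to find bases of the $X_J$, $J<\infty$, with uniformly bounded constants. Order each $\Gamma_j$. Then order the tree $\Delta_0\cup\dots\cup\Delta_J$ lexicographically, with each node preceding its extensions.

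Let $\Lambda$ be an initial segment with last element $t_0$. Let $Q$ be the coordinate projection of $H^J$ onto $\Lambda$. Let $Q'$ be the coordinate projection onto the set of children of members of $\Lambda$.

Suppose $t$ is neither $t_0$ nor an ancestor of $t_0$. Then a child of $t$ belongs to $\Lambda$ exactly when $t$ does. So on each level $j\ge1$ the projections $Q$ and $Q'$ differ on at most one slice. The vector $\Omega x$ vanishes on level $0$, and (ii) gives $|(Q-Q')\Omega x|\le|x|$.

Put $x'=(2Q-I)x$. Then $Qx=\frac12(x+x')$, and $Q'\Omega x=\frac12(\Omega x+\Omega x')$ by (iii). Quasilinearity gives $|\Omega Qx-Q'\Omega x|\le|x|$. Hence
$$|\Omega Qx-Q\Omega x|\le2|x|.$$
It follows that $\langle Qy-\Omega Qz,x\rangle+\langle Qz,\Omega x\rangle$ differs from $\langle y-\Omega z,Qx\rangle+\langle z,\Omega Qx\rangle$ by at most $4|z||x|$. Thus $\rho(Qy,Qz)\le5\rho(y,z)$, and $Q\times Q$ has norm at most $10$ on $X_J$.

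The rank-one coordinate projections $v\mapsto B(v,(0,e))\,(e,0)$ have norm at most $2$. Therefore the vectors $(e,0),(0,e)$, listed in the above order of the $e$'s, form a basis with constant at most $12$.

So $W$ has a basis, and hence the AP. The nuclear operator in Theorem 2 now exists by Theorem 1(b), or by [FJ1]. ∎

## 7. Proof of Theorem 4

Fix $m\ge2$, and let $l$ be least with $n_l\ge m$. Then $l\le\log^*m$. We show that the type 2 and cotype 2 constants of $X_J$, computed with $m$ vectors, are at most $C\lambda_l$.

**Type.** Write $\Phi=\Phi'+\Phi''$, where $\Phi'$ collects the terms $\Omega_j$ and $\Omega_j^\sharp$ with $j<l$. Then $|\Phi'h|\le3\lambda_l|h|$, and $\Phi''$ is $\kappa$-quasilinear with $\kappa=2n_l^{-1/4}\le 2m^{-1/4}$.

Given vectors $(y_i,h_i)$, $i\le m$, put $r=(\sum|h_i|^2)^{1/2}$. For independent random signs $\varepsilon_i$ and a homogeneous map $\Psi$, define
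$$\delta(\Psi)=\Bigl(\mathbb E\Bigl|\Psi\Bigl(\sum\varepsilon_ih_i\Bigr)-\sum\varepsilon_i\Psi h_i\Bigr|^2\Bigr)^{1/2}.$$
The bound on $\Phi'$ gives $\delta(\Phi')\le6\lambda_lr$.

For $\Phi''$ we use the halving argument of [ELP]. Split the sum into two halves. The defect from adding the two halves has $L_2$-norm at most $2\sqrt2\,\kappa r$. The defects within the halves are independent and symmetric, hence orthogonal. By induction,
$$\delta(\Phi'')\le2\sqrt2\,\kappa\lceil\log_2m\rceil\, r\le Cr .$$
By (6),
$$\Bigl(\mathbb E\Bigl\|\sum\varepsilon_i(y_i,h_i)\Bigr\|^2\Bigr)^{1/2}\le\frac32\Bigl(r+\Bigl(\sum|y_i-\Phi h_i|^2\Bigr)^{1/2}+\delta(\Phi)\Bigr)\le C\lambda_l\Bigl(\sum\|(y_i,h_i)\|^2\Bigr)^{1/2}.$$

**Cotype.** For $v=(y,z)$ let $\nu=\sup_{\|v'\|\le1}|B(v,v')|$. Testing with $(x,0)$ gives $|z|\le\nu$. Testing with $(\Phi x,x)$ and using (5) and (6) gives $\sigma(v)\le\frac32\nu+\frac12|z|$. Hence $\|v\|\le3\nu$.

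Given $\xi_1,\dots,\xi_m\in X_J$, choose $\xi_i'$ with $\|\xi_i'\|=\|\xi_i\|$ and $B(\xi_i,\xi_i')\ge\frac14\|\xi_i\|^2$. The type estimate, applied to the $\xi_i'$, gives
$$\frac14\sum\|\xi_i\|^2\le\mathbb E\,B\Bigl(\sum\varepsilon_i\xi_i,\sum\varepsilon_i\xi_i'\Bigr)\le C\lambda_l\Bigl(\mathbb E\Bigl\|\sum\varepsilon_i\xi_i\Bigr\|^2\Bigr)^{1/2}\Bigl(\sum\|\xi_i\|^2\Bigr)^{1/2}.$$
This is the cotype estimate.

Both estimates pass to $\ell_2$-sums, so they also hold in $W$. By the theorems of Kwapień [Kw] and Tomczak-Jaegermann [TJ], the distance from an $m$-dimensional space to $\ell_2^m$ is at most an absolute constant times the product of its type 2 and cotype 2 constants computed with $m$ vectors. Therefore both spaces satisfy $D_m\le C\lambda_l^2\le C(1+\log^*m)^4$. ∎
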